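\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm}
\usepackage{a4wide}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\z}{{\mathfrak z}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Riem}{\operatorname{Riem}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\GL}{\operatorname{GL}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{definition}[equation]{Definition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[equation]{Example}

\begin{document}

\title[Type-III Ricci flow and geometric decompositions]
{Type-III Ricci flow and geometric decompositions in higher dimensions}
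\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that every closed graph manifold, in the sense of Frigerio, Lafont
and Sisto, carries an open set of metrics whose Ricci flows exist for all
time, are of type III, and split the manifold into its geometric pieces. After
rescaling, each piece converges to an expanding soliton on an \'etale groupoid.
We also show that in an arbitrary type-III solution, of any dimension, an
incompressible piece of this kind persists once it has formed. The main tool is
a universal bound on the speed at which the Ricci flow can change a collapsed
torus neck.
\end{abstract}

\maketitle

\section{Introduction}

A Ricci flow solution $g(\cdot)$ that exists for all large $t$ is of type III
if $|\Riem(g(t))| \le K/t$ for some constant $K$. Its long-time behavior is
recorded by the rescaled solutions $g_s(t) = s^{-1} g(st)$. Lott proved that
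these subconverge, as $s \to \infty$, to Ricci flows on \'etale groupoids, and
he asked whether they approach expanding solitons \cite{Lott2007}. Behind the
question is the hope that the Ricci flow cuts a manifold into geometric pieces,
some of them collapsed, each of which tends to a soliton.

Much of this has been confirmed in dimension three. Hamilton proved that
hyperbolic pieces persist once they have formed \cite{Hamilton1999}, and
Perelman removed his curvature assumption \cite{Perelman2003}. Bamler proved
that every immortal solution on a closed $3$-manifold is of type III, and that
its pieces are joined by long necks which collapse along tori
\cite{Bamler2018}. Lott found the limits when the diameter is $O(\sqrt t)$
\cite{Lott2010}, and recently proved this diameter bound for the Euclidean,
Nil and Sol geometries \cite{Lott2026}.

In higher dimensions, the convergence theorems that we know concern a single
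geometry. They treat homogeneous solutions \cite{Lott2007,BL2018}, invariant
solutions on bundles with nilpotent fiber \cite{Lott2010,Gindi2024},
perturbations of a stable Einstein metric such as a cusped hyperbolic metric
\cite{Bamler2014}, and K\"ahler solutions. Apart from examples derived from
products with three-dimensional solutions, we know of no closed solution that
has been shown to break up into several pieces. The three-dimensional arguments
use curvature pinching, the Gauss--Bonnet theorem on minimal surfaces, and the
fact that Einstein metrics have constant curvature. They do not extend.

In this paper we show that the Ricci flow carries out the decomposition for the
graph manifolds of Frigerio, Lafont and Sisto \cite{FLS2015}. Let $N$ be a
complete noncompact hyperbolic manifold of finite volume and dimension
$m \ge 3$, with toral cusps. We normalize it by $\Ric(g_N) = -\frac12 g_N$.
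Let $\overline N$ be the result of truncating the cusps. A {\em piece} is a
product $\overline N \times T^k$ with $k \ge 0$. A closed $n$-dimensional
{\em graph manifold} is obtained from finitely many $n$-dimensional pieces by
gluing their boundary tori in pairs, using affine diffeomorphisms. The numbers
$m$ and $k$ may vary from piece to piece, and the gluing maps are arbitrary.
To a piece we attach the expanding soliton
\begin{equation} \label{soliton}
t \, g_N + g_{\R^k} \quad \text{on the groupoid} \quad
(N \times \R^k) \rtimes \R^k.
\end{equation}

\begin{theorem} \label{main}
Let $M$ be a closed graph manifold with pieces $\overline N_v \times T^{k_v}$.
There is a nonempty $C^\infty$-open set of metrics on $M$ such that the Ricci
flow starting from any one of them at time $1$ has the following properties.\\
1. It exists for all $t \ge 1$ and is of type III. The injectivity radius of
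the universal cover is at least a constant times $\sqrt t$.\\
2. For each $v$ there are points $p_v(s) \in M$ such that
$(M, p_v(s), g_s(\cdot))$ converges, as $s \to \infty$, to the soliton
\eqref{soliton} of the $v$-th piece. In particular,
$(M, p_v(t), t^{-1} g(t))$ converges to $N_v$ in the pointed
Gromov--Hausdorff topology.\\
3. Suppose that $s_i \to \infty$ and that the $g_{s_i}(1)$-distance from
$q_i \in M$ to every $p_v(s_i)$ tends to infinity. After passing to a
subsequence, the lifts of $(M, q_i, g_{s_i}(\cdot))$ to the universal cover
converge to an $\R^{n-1}$-invariant flow on $\R \times \R^{n-1}$, and
$(M, q_i, g_{s_i}(1))$ converges to a one-dimensional space.
\end{theorem}

So the picture that Hamilton, Perelman and Bamler found in dimension three
occurs stably in every dimension, with collapsed and noncollapsed pieces side
by side. These solutions have $t^{-1/2} \diam(M, g(t)) \to \infty$, and no
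symmetry is imposed on them. Four-dimensional graph manifolds have no Einstein
metrics \cite{DiCerbo2024}, and in each dimension $n \ge 4$ there are graph
manifolds without any locally CAT(0) metric \cite{FLS2015}.

The second theorem is a version of Hamilton's persistence theorem that holds in
all dimensions and allows collapse. It says that once a type-III solution comes
close to one of the solitons \eqref{soliton}, incompressibly, it converges to
that soliton. Nothing is assumed about the rest of the manifold beyond the
curvature bound. Write $N_D$ for $N$ with its cusps truncated at depth $D$.

\begin{theorem} \label{persist}
Given $N$, $k$ and $K$, there is a $\delta > 0$ with the following property.
Let $(M, g(t))$, $t \ge t_0 > 0$, be a complete Ricci flow of dimension $m+k$
with $|\Riem| \le K/t$. Suppose that $\phi : N_{1/\delta} \times T^k \to M$ is a
$\pi_1$-injective embedding, and that $\phi^*(t_0^{-1} g(t_0))$ is
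$\delta$-close in $C^{[1/\delta]}$ to the product of $g_N$ with a flat metric
of diameter less than $\delta$. Let $\widehat M$ be the cover of $M$ that
corresponds to the image of $\phi$. Then there are points
$p(s) \in \widehat M$ such that $(\widehat M, p(s), g_s(\cdot))$ converges to
\eqref{soliton} as $s \to \infty$.
\end{theorem}

The difficulty in both theorems is that the necks are not close to any soliton.
A neck could move up a cusp and destroy a piece. The reason that this does not
happen is a comparison of two speeds. On a neck the metric is approximately
$ds^2 + G(s)$, where $G$ is a curve in the symmetric space
$\GL(n-1,\R)/O(n-1)$. A cusp corresponds to a geodesic. As the piece expands,
it lays down more of this geodesic, at the speed
$\frac12 \sqrt{m-1} \ge 1/\sqrt2$ with respect to $\log t$. We prove that in
the long run no point of the curve moves faster than $2/3$. Since
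$2/3 < 1/\sqrt2$, the neck falls behind, whatever its shape.

Theorem \ref{main} concerns an open set of initial metrics, not all initial
metrics. As in \cite{Hamilton1999}, the basepoints are allowed to drift. We do
not decide whether the limits in the necks are solitons. Pieces with $m = 2$
are not covered, and Example \ref{cosh} shows where the argument fails for them.

The paper is arranged as follows. Section \ref{groups} contains preliminaries
on limits of group actions. In Section \ref{necks} we prove the speed bound and
deduce a rigidity statement for cusps. Theorem \ref{persist} is proved in
Section \ref{persistence} and Theorem \ref{main} in Section \ref{graph}. Each
section opens with a fuller summary.

\section{Limits of Group Actions} \label{groups}

In this section we fix a normalization and collect some facts about isometries
with small displacement. We then say what it means for a flow to stay close to
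the soliton \eqref{soliton}. It is convenient to do this on a covering space,
where there is no collapse.

\subsection{Normalization}

Flows are complete, connected and $n$-dimensional. Put $\tau = \log t$ and
$\widehat g(\tau) = t^{-1} g(t)$. Replacing $g$ by $g_s$ shifts $\tau$.
{\em Unless we say otherwise, distances, norms and derivatives refer to
$\widehat g$.} The type-III condition then reads $|\Riem| \le K$. Limits are
smooth pointed limits, obtained from Hamilton's compactness theorem
\cite{Hamilton1995}, and we pass to subsequences without comment. Groups act by
isometries of every time slice. We write $d_\gamma(y) = d(y, \gamma y)$.

Suppose that $(Y_i, y_i) \to (Y, y)$, with $|\Riem| \le K$. We use three
standard facts.\\
(F1) A sequence of groups $\Lambda_i$ acting on $Y_i$ has a {\em limit group}
$\Lambda$. This is the closed subgroup of $\Isom(Y)$ that consists of the
limits of elements of $\Lambda_i$. The spaces $Y_i/\Lambda_i$ converge to
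$Y/\Lambda$ in the pointed Gromov--Hausdorff topology \cite{FY1992}.\\
(F2) There is a $\mu = \mu(n,K) > 0$ such that, for a proper action of a
discrete group on $Y_i$, the elements that move a given point by less than
$\mu$ generate a virtually nilpotent group. This is the Margulis lemma; see
\cite[Corollary 1.15]{BGT2012}. For free proper actions, the limit group has a
nilpotent identity component \cite{Fukaya1988}.\\
(F3) If $\gamma_i$ are nontrivial isometries and
$\epsilon_i = \sup_{B(y_i,1)} d_{\gamma_i} \to 0$, then
$\epsilon_i^{-2} d_{\gamma_i}^2$ converges smoothly to $|\xi|^2$ for a nonzero
Killing field $\xi$. The flow of $\xi$ is a limit of powers of $\gamma_i$.

\subsection{Short generators}

The following lemma is a case of the familiar relation between rank and
dimension in collapsing theory.

\begin{lemma} \label{rank}
Suppose that $\Lambda_i \cong \Z^r$ acts properly on $Y_i$ and has a basis
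whose displacements at $y_i$ tend to zero. Let $Z$ be the limit group and
$Z^\circ$ its identity component.\\
1. We have $\dim Zy \ge r$, and there is a chain of closed subgroups
$1 = Z_0 \subset \ldots \subset Z_r = Z$ in which each $Z_j/Z_{j-1}$ is
noncompact.\\
2. If $r = n-1$ and each $Y_i/\Lambda_i$ is noncompact, then
$Z^\circ \cong \R^{n-1}$ acts freely on $Y$, with quotient $\R$.
\end{lemma}
\begin{proof}
Let $\Lambda_{i,j}$ be generated by the first $j$ basis elements
$\gamma_{i,1}, \ldots, \gamma_{i,j}$, and let $Z_j$ be its limit. By
properness, $d(\gamma_{i,j}^l y_i, \Lambda_{i,j-1} y_i)$ tends to infinity with
$l$. Its increments in $l$ tend to zero as $i \to \infty$. Hence for every
$R > 0$ there is a $z \in Z_j$ with $d(zy, y) = d(zy, Z_{j-1} y) = R$. Large
values of $R$ show that $Z_j/Z_{j-1}$ is noncompact. Small values show that
$\dim Z_j y > \dim Z_{j-1} y$, since both orbits are closed submanifolds.

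In case 2, $Y/Z$ is noncompact by (F1), so $\dim Zy = n-1$. As $Z$ is abelian,
the stabilizer of $y$ fixes $Zy$ pointwise and has order at most two. Thus
$\dim Z = n-1$. The discrete group $Z/Z^\circ$ acts properly and not
cocompactly on the one-dimensional space $Y/Z^\circ$, so it is finite. Write
$Z^\circ = \R^a \times T^b$ with $a + b = n-1$. The chain in part 1 forces
$a \ge n-1$. Finally, a proper action of $\R^{n-1}$ is free.
\end{proof}

\begin{lemma} \label{subsolution}
Fix bounds for the curvature and its derivatives, and a lower bound for the
injectivity radius. There is an $\epsilon > 0$ with the following property. Let
$f = \sum_{a=1}^{n-1} d_{\gamma_a}^2$ for isometries $\gamma_a$ of the flow. If
at some time $f \le f(y) \le \epsilon^2$ on $B(y,1)$, then
$\partial_\tau f(y) \le -\frac12 f(y)$ at that time.
\end{lemma}
\begin{proof}
Otherwise let $\epsilon \to 0$. By (F3), $f/f(y)$ converges to
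$\sum_a |\xi_a|^2$ for Killing fields $\xi_a$. This function has a local
maximum equal to $1$ at $y$, and its $\tau$-derivative there is at least
$-\frac12$. But a Killing field satisfies
$(\partial_\tau - \Delta) |\xi|^2 = -2|\nabla \xi|^2 - |\xi|^2$.
\end{proof}

\subsection{The model} \label{model}

Fix $N$, $k$ and $K$, with $n = m+k$, and put
\[
\kappa = \frac{1}{2(m-1)}, \qquad \pi = \pi_1(N), \qquad
\Gamma = \pi \times \Z^k, \qquad X = H^m \times \R^k.
\]
Here $H^m$ is the universal cover of $N$, of curvature $-\kappa$. The
{\em model flow} is $t g_{H^m} + g_{\R^k}$. Each of its normalized time slices
is isometric to $X$. The group $\Gamma$ acts on $X$ through $\pi$, with $\Z^k$
acting trivially. Fix a point $o \in X$ and a finite generating set of $\Gamma$
that contains the standard basis of $\Z^k$. For a parabolic fixed point $\zeta$
of $\pi$, let $\pi_\zeta \cong \Z^{m-1}$ be its stabilizer and put
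$\Lambda_\zeta = \pi_\zeta \times \Z^k$. If $\zeta \ne \zeta'$, then the group
generated by $\pi_\zeta$ and $\pi_{\zeta'}$ is not virtually nilpotent.

\begin{definition}
A flow $Y$ is {\em admissible} if $|\Riem| \le K$ and $\Gamma$ acts properly on
it. An {\em $\epsilon$-chart} centered at $p \in X$ is an embedding
$\psi : B(p, 1/\epsilon) \to Y$ such that $\psi^* \widehat g$ is
$\epsilon$-close to the metric of $X$ in $C^{[1/\epsilon]}$. In a flow with a
$\Gamma$-action, a point $(y,\tau)$ is {\em $\epsilon$-standard} if at time
$\tau$ there is an $\epsilon$-chart centered at $o$, with $\psi(o) = y$, such
that $d(\gamma \psi(p), \psi(\gamma p)) < \epsilon$ for all generators $\gamma$
and all $p \in B(o,1)$. An {\em $\epsilon$-track} is a piecewise constant curve
$x(\tau)$ of $\epsilon$-standard points, whose jumps have size at most $1$ and
are at least one unit of $\tau$ apart.
\end{definition}

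\begin{lemma} \label{basic}
The following hold for admissible flows.\\
1. Given $L$ and $\epsilon$, there is a $\delta$ such that if $(y,\tau)$ is
$\delta$-standard, then $(y,\tau')$ is $\epsilon$-standard for all
$\tau' \in [\tau, \tau+L]$ at which the flow is defined.\\
2. If $y_i \in Y_i$ is $\epsilon_i$-standard and $\epsilon_i \to 0$, then the
limit group of $\Z^k$ is the group $\R^k$ of translations.\\
3. Along an $\epsilon$-track, let $D(\tau)$ be the largest displacement on
$B(x(\tau),1)$ of a basis element of $\Z^k$. If $\epsilon$ is small, then
$D(\tau+1) \le e^{-1/3} D(\tau)$.
\end{lemma}
\begin{proof}
Part 1 follows from compactness and the uniqueness of complete Ricci flows of
bounded curvature \cite{CZ2006}. In part 2, the limit group commutes with
$\pi$, so it lies in $\Isom(\R^k)$. It is abelian and, by Lemma \ref{rank}, it
has an open orbit in $\R^k$. Hence it is the translation group. For part 3, let
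$\epsilon \to 0$ and apply (F3) to the basis elements. By part 2 the resulting
Killing fields are translations of $\R^k$. In the model flow their lengths are
constant in space and proportional to $e^{-\tau/2}$.
\end{proof}

\begin{lemma} \label{cusps}
1. A closed subgroup of $\Isom(X)$ that contains $\pi \times \R^k$ and has a
nilpotent identity component permutes the parabolic fixed points of $\pi$.\\
2. In the setting of Lemma \ref{basic}.2, let $\Gamma_i' \supset \Gamma$ act
freely and properly on $Y_i$, and let $\phi_i \in \Gamma_i'$ converge to
$\phi$. For each parabolic fixed point $\zeta$ and all large $i$, the groups
$\phi_i \Lambda_\zeta \phi_i^{-1}$ and $\Lambda_{\phi \zeta}$ generate a
virtually nilpotent group.\\
3. In the same setting, the limit group of $\Gamma$ is $\pi \times \R^k$.
\end{lemma}
\begin{proof}
In part 1 the group contains the translations of $\R^k$, so its projection to
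$\Isom(H^m)$ is closed. The Lie algebra of the projection is nilpotent and is
normalized by the Zariski dense group $\pi$. It is therefore zero. So the
projection is a lattice that contains $\pi$ with finite index, and it has the
same parabolic fixed points as $\pi$.

Part 1 applies to the limit of $\Gamma_i'$, by (F2). If $p$ is deep in a
horoball at $\zeta$, then both groups in part 2 have bases with small
displacement near $\phi p$. Now use the Margulis lemma.

For part 3, write $\phi_i = (\gamma_i, z_i) \in \pi \times \Z^k$. Part 2 gives
$\gamma_i \zeta = \phi \zeta$ for large $i$. An element of $\pi$ is determined
by the images of two parabolic fixed points, so $\gamma_i$ is eventually
constant. Then $z_i$ converges to a translation.
\end{proof}

\section{Torus Necks} \label{necks}

In this section we study Ricci flows on $\R \times \R^{n-1}$ that are invariant
under translations of the second factor and have bounded curvature on compact
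time intervals. We call them {\em invariant flows}. We bound the speed with
which the metrics on the orbits change. We then show that an invariant flow
which has had a cusp at one end since $t=0$ is a cusp everywhere.

\subsection{The speed bound} \label{speedsection}

In this subsection we use the unnormalized metric $g(t)$. The mixed components
of its Ricci tensor vanish, so the curves orthogonal to the orbits do not
depend on $t$. We can write $g = ds^2 + G$, where $s$ is arclength and $G$
takes values in the space ${\mathcal P}$ of inner products on $\R^{n-1}$. We
give ${\mathcal P}$ the nonpositively curved metric
$|\dot G|^2 = \frac14 \Tr (G^{-1} \dot G)^2$, with covariant derivative $D$.
Put
\[
A = \tfrac12 G^{-1} G_s, \qquad e = \Tr A^2 = |G_s|^2, \qquad
V = D_s G_s = 2 G A_s.
\]
Thus $A$ is the shape operator of the orbits and $|V| = |A_s|$. The curvature
of $g$ is given by $A_s + A^2$ and $A \wedge A$. Riccati comparison on the
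complete line gives $e \le C \sup |\Riem|$. Hence $\sup |\Riem|$ and
$\sup (|V| + e)$ bound each other, up to factors that depend only on $n$.

The Ricci flow equations are
\[
\tfrac12 G^{-1} G_t = A_s + (\Tr A) A, \qquad
\partial_t (ds) = (\Tr A_s + e) \, ds.
\]
After pulling back by the flow of the bounded vector field
$-(\Tr A) \partial_s$, they become
\begin{equation} \label{curveflow}
G_t = V, \qquad \partial_t (ds) = e \, ds.
\end{equation}
This form of the equations goes back to \cite{Lott2010}. We use it for the rest
of the section. The bound on $e$ below is that of Lott and \v{S}e\v{s}um
\cite{LS2014}, and bounds of the form $|V| \le C/t$ follow from the curvature
estimates of \cite{LS2014,Wood2026}. What matters here is the constant.

\begin{proposition} \label{speed}
An invariant flow satisfies
\[
(\partial_t - \partial_s^2) \, e \le -2e^2, \qquad
(\partial_t - \partial_s^2) (|V| + e) \le -\tfrac32 (|V| + e)^2.
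\]
If it is defined for $t \in (0,1]$, then $te \le \frac12$ and
$t(|V| + e) \le \frac23$.
\end{proposition}
\begin{proof}
Put $T = G_s$. Since $[\partial_t, \partial_s] = -e \, \partial_s$, we have
\[
D_t T = D_s V - eT, \qquad
D_t V = D_s^2 V - e_s T - 2eV + R^{\mathcal P}(V,T)T.
\]
Using $e_s = 2 \langle V, T \rangle$ and the sign of the curvature of
${\mathcal P}$, we obtain
\[
(\partial_t - \partial_s^2) \, e = -2|V|^2 - 2e^2, \qquad
(\partial_t - \partial_s^2) |V|^2 \le -2|D_s V|^2 - 4e|V|^2.
\]
By Kato's inequality, $(\partial_t - \partial_s^2)|V| \le -2e|V|$ in the weak
sense. Add this to the equation for $e$ and use
$x^2 + xy + y^2 \ge \frac34 (x+y)^2$. The last statement follows from the
maximum principle.
\end{proof}

\begin{corollary} \label{neckbound}
Given $K_2$, there is a $K_0 = K_0(n,K_2)$ with the following property. If an
invariant flow is defined on $(0,t]$, or satisfies $t'|\Riem| \le K_2$ at some
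time $t' \le t$, then at time $t$ it satisfies $t|\Riem| \le K_0$ and
$\inj \ge \sqrt{t/K_0}$.
\end{corollary}
\begin{proof}
By Proposition \ref{speed}, $\max(\frac23, \sup t(|V|+e))$ is nonincreasing.
This gives the curvature bound. The bound on $e$ makes each ball of radius
$\sqrt t$ uniformly bi-Lipschitz to a region in Euclidean space. So its volume
is bounded below, and then so is the injectivity radius \cite{CGT1982}.
\end{proof}

\subsection{Rigidity of the cusp}

We return to the normalized metric for $s$, $A$, $e$ and $|V|$, but keep $G$
unnormalized. For a flow on $(0,1]$ we then have
\begin{equation} \label{normalized}
G_\tau = V, \qquad \partial_\tau (ds) = (e - \tfrac12) \, ds, \qquad
e \le \tfrac12, \qquad |V| \le \tfrac23.
\end{equation}
Let $\z \subset \R^{n-1}$ be a subspace of dimension $k$, with $m = n-k \ge 3$.
Let $\Pi$ be the $G$-orthogonal projection onto $\z^\perp$. Fix finitely many
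vectors $\xi_a \in \R^{n-1}$, not all in $\z$, and put
$\sigma = -\frac12 \log \sum_a |\Pi \xi_a|^2$.

\begin{proposition} \label{cusprigidity}
Let $g(t)$, $t \in (0,1]$, be an invariant flow. Suppose that there is a
continuous family of half-lines $I_\tau = (-\infty, r(\tau)]$, $\tau \le 0$, on
each of which $\sigma$ runs from $-\infty$ to its maximum value $0$ at
$r(\tau)$. Suppose that for some constants $a, C > 0$,
\begin{equation} \label{cusphyp}
|A + \sqrt\kappa \, \Pi| + |V| \le C e^{a\sigma} \quad \text{on } I_\tau
\end{equation}
for all $\tau$. Then $g(\cdot)$ is the model flow, $\z$ acts by translations of
$\R^k$, and the orbits are products of horospheres with $\R^k$.
\end{proposition}
\begin{proof}
Put $c = \frac12 \sqrt{m-1}$, so that $c > \frac23$. Write
$\Box = \partial_\tau - \partial_s^2$. Constants below do not depend on $\tau$.

{\em Step 1. The backward limit.} On $I_\tau$, \eqref{cusphyp} gives
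\[
|e - \tfrac12| + |\sigma_s - \sqrt\kappa| + |\sigma_\tau - \tfrac12|
\le C e^{a\sigma}.
\]
After shortening the half-lines and adding a constant to $\sigma$, we may
assume that the right-hand side is small. Then $I_\tau$ grows as $\tau$
decreases. At each point of $J = \bigcup_\tau I_\tau$, the errors are
integrable as $\tau \to -\infty$. Hence $G$, $ds$ and $\sigma - \tau/2$
converge on $J$. The limit of $G$ is a geodesic of speed $1/\sqrt2$, and the
limit of $\sigma - \tau/2$ has derivative $\sqrt\kappa$. Since
$(2\kappa)^{-1/2} = 2c$, there is a unit speed geodesic
$\alpha : \R \to {\mathcal P}$ with
\begin{equation} \label{neargeodesic}
d \big( G(x,\tau), \, \alpha(2c \, \sigma(x,\tau) - c\tau) \big)
\le C e^{a \sigma(x,\tau)} \quad \text{for } x \in I_\tau.
\end{equation}

{\em Step 2. Every point comes from the cusp.} By \eqref{neargeodesic},
$G(r(\tau),\tau)$ is within a bounded distance of $\alpha(c|\tau|)$. By
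\eqref{normalized}, $G(r(\tau),0)$ is within $\frac23|\tau|$ of
$G(r(\tau),\tau)$. As $c > \frac23$, the point $G(r(\tau),0)$ goes to infinity
when $\tau \to -\infty$. Hence $r(\tau) \to \infty$ and $J = \R$.

Let $b$ be the Busemann function on ${\mathcal P}$ with $b(\alpha(l)) = -l$. It
is smooth and convex, and $|\nabla b| = 1$. Put
\[
\beta = b(G) - c\tau, \qquad \rho = d(G, \alpha(\R)).
\]
On $I_\tau$ we have $\beta = -2c\sigma + O(1)$ and $\rho \le C e^{a\sigma}$. A
point $x$ to the right of $I_\tau$ equals $r(\tau')$ for some $\tau' < \tau$.
The speed bound on $[\tau',\tau]$ gives
\begin{equation} \label{right}
\beta(x,\tau) \le C - (c - \tfrac23)(\tau - \tau'), \qquad
\rho(x,\tau) \le C + \tfrac23 (\tau - \tau').
\end{equation}

{\em Step 3. A comparison principle.} By convexity, $\Box \beta \le -c$. Also
$\beta_s^2 \le e$. So for $\lambda > 0$,
\[
\Box \, e^{-\lambda\beta} \ge (\lambda c - \lambda^2 e) \, e^{-\lambda\beta}.
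\]
Suppose that $w \ge 0$ satisfies
$\Box w \le (\lambda c - \lambda^2 e - \epsilon) w$ wherever it is positive,
for some $\epsilon > 0$. Suppose also that $w e^{\lambda\beta}$ is bounded on
$\R \times (-\infty,0]$ and tends to zero at both ends of $\R$, locally
uniformly in $\tau$. By the maximum principle, $\sup w e^{\lambda\beta}$ decays
at least like $e^{-\epsilon\tau}$. Letting the initial time go to $-\infty$, we
find that $w = 0$.

{\em Step 4.} The distance to a geodesic is convex, so $\Box \rho \le 0$ where
$\rho > 0$. By \eqref{right}, Step 3 applies to $w = \rho$ if $\lambda$ is
small. Hence $G = \alpha(l)$ for a function $l$ with $\Box l = 0$. Its
derivative $p = l_s$ satisfies
\[
p^2 = e \le \tfrac12, \qquad \Box p = (\tfrac12 - e) \, p.
\]
The negative part of $p$ is bounded and vanishes on $I_\tau$. As
$c > \frac12$, Step 3 applies to it with $\lambda = 1$. Thus $p \ge 0$. Now
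$w = 1/\sqrt2 - p$ is bounded, satisfies $\Box w \le 0$, and is
$O(e^{a\sigma})$ on $I_\tau$. Step 3 with small $\lambda$ gives
$p = 1/\sqrt2$.

So $V = 0$ and $A$ is constant in $s$. Letting $s \to -\infty$ in
\eqref{cusphyp}, we see that the eigenvalues of $A$ are $-\sqrt\kappa$ and $0$,
and that its kernel is $\z$. This proves the proposition.
\end{proof}

\begin{example} \label{cosh}
If $m = 2$, then $c = \frac12$ and the proposition is false. The flow
$t \, (ds^2 + \cosh^2(s/\sqrt2) \, dx^2)$ satisfies \eqref{cusphyp}, but its
orbits are not horocycles. At $s = 0$ one has $|V| = \frac12$, so the waist
exactly keeps pace with the ends.
\end{example}

\section{Persistence of a Piece} \label{persistence}

In this section we prove Theorem \ref{persist}, with the notation of Subsection
\ref{model}. The main step is to show that a limit flow which has been near the
model since $t=0$ is the model. We measure how far down the cusps the flow
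remains close to the model. A linear estimate shows that the deviation decays
exponentially away from that depth. Proposition \ref{cusprigidity} then allows
us to increase the depth.

\subsection{Limit flows}

Consider admissible flows that have $\epsilon$-tracks for $\tau \in [-L_i,0]$,
where $L_i \to \infty$. Their limit, based at the ends of the tracks, will be
called an {\em $\epsilon$-limit}. It is a flow $Y$ on $t \in (0,1]$ with a
$\Gamma$-action and a $2\epsilon$-track $x(\tau)$. The action need not be
proper.

\begin{theorem} \label{liouville}
There is an $\epsilon_0 = \epsilon_0(N,k,K) > 0$ such that for
$\epsilon \le \epsilon_0$, every $\epsilon$-limit is equivariantly isometric to
the model flow.
\end{theorem}

Choose a parabolic fixed point for each cusp of $N$, and denote the associated
groups by $\pi_j$ and $\Lambda_j$. Let $Z$, $\overline\Lambda_j$ and
$\overline\Gamma$ be the limit groups of $\Z^k$, $\Lambda_j$ and $\Gamma$ on
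$Y$. The group $Z$ is central in $\overline\Gamma$. Let $\z$ be its Lie
algebra. By a diagonal argument, a limit of $\epsilon$-limits is also a limit
of admissible flows, so Lemma \ref{rank} can be applied to it.

From now on $\epsilon$ is small. By Lemma \ref{basic}.3, $\Z^k$ acts trivially
on $Y$. By Lemma \ref{rank}, $\dim \z \ge k$. As $\epsilon \to 0$, any limit of
$\z$ in the charts along the track is an abelian algebra of the same dimension
that commutes with $\pi$. It lies in the Lie algebra of $\Isom(\R^k)$, in which
the only abelian subalgebra of dimension at least $k$ consists of the
translations. So $\dim \z = k$, and $\z$ tends to the algebra of translations.

Wherever $\z$ acts locally freely, $Y$ is locally a Riemannian submersion with
fiber $\R^k$. Let $g_B$ be the normalized metric on the local base and let $F$
be the curvature of the horizontal distribution. Let $G$ be the Gram matrix,
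for $g(t)$, of a basis of $\z$. Put
\[
h = \Ric(g_B) + \tfrac12 g_B, \qquad P = G^{-1} dG, \qquad u = (h,P,F).
\]
These tensors are $\overline\Gamma$-invariant, and they vanish on the model.
Up to a Lie derivative along $\nabla \log \sqrt{\det G}$, the Ricci flow
equations have the form \cite[Section 4]{Lott2010}
\begin{gather*}
G^{-1} \partial_\tau G = -d^* P + P * P + F * F, \qquad
\partial_\tau F = -d(d^* F + P * F), \\
\partial_\tau g_B = -2h + P * P + F * F.
\end{gather*}
Also $dF = 0$ and $dP = -P \wedge P$. So $(P,F)$ solves a homogeneous linear
parabolic system whose coefficients depend on the solution. The tensor $h$
solves a linear parabolic equation whose source involves two derivatives of
$P * P$ and $F * F$. Consequently, in a region close to the model, the
derivatives of $u$ are bounded by a constant times the supremum of $|u|$ on a
parabolic neighborhood.

We write $F$ in a normalized orthonormal frame of $\z$, which multiplies it by
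$e^{-\tau/2}$. The linearized system on $H^m$ is then
\begin{equation} \label{linear}
\partial_\tau h = \Delta h + 2\kappa (h - (\Tr h) g), \qquad
\partial_\tau P = -dd^* P, \qquad
\partial_\tau F = -dd^* F - \tfrac12 F,
\end{equation}
with $P$ and $F$ closed.

In the next lemma, $\sigma$ denotes $\sqrt\kappa$ times a Busemann function
that increases into the cusp. In case 1 we extend it by a bounded function over
the compact part of $N$. The calculation for $h$ in case 2 is the usual one on
a cusp; compare \cite{Anderson2006,Bamler2014}.

\begin{lemma} \label{linearliouville}
Let $u$ solve \eqref{linear} for $\tau \le 0$, with $|u| \le C e^{\sigma/2}$.
Then $u = 0$ in each of the following cases.\\
1. The solution is defined on $N$, and $P$ is exact.\\
2. The solution is defined on $H^m$, and is invariant under the translations of
the horospheres $\{\sigma = \text{const}\}$.
\end{lemma}
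\begin{proof}
In case 1, the cross-sections of the cusps have volume $C e^{-(m-1)\sigma}$,
and $m \ge 3$. So $u$, its derivatives and a primitive of $P$ are in $L^2$,
uniformly in $\tau$. Koiso's identity \cite{Koiso1978} gives
$\int |\nabla h|^2 \ge \kappa \int (m|h|^2 - (\Tr h)^2)$. If $\lambda_1 > 0$ is
the spectral gap for functions on $N$, then
\[
\frac{d}{d\tau} \|h\|^2 \le -2\kappa(m-2) \|h\|^2, \qquad
\frac{d}{d\tau} \|P\|^2 \le -2\lambda_1 \|P\|^2, \qquad
\frac{d}{d\tau} \|F\|^2 \le -\|F\|^2.
\]
These norms are bounded for all $\tau \le 0$, so they vanish.

In case 2, rescale space and time so that the metric is
$d\sigma^2 + e^{-2\sigma} \sum_i (dx^i)^2$. Use the orthonormal frame
$e_0 = \partial_\sigma$, $e_i = e^\sigma \partial_i$, and let a prime denote
$\partial_\sigma$. Since $P$ and $F$ are closed, their components $P_i$ and
$F_{ij}$ are proportional to $e^\sigma$ and $e^{2\sigma}$. The growth bound
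makes them vanish. The other components satisfy
\[
\partial_\tau P_0 = P_0'' - (m-1) P_0', \qquad
\partial_\tau F_{0i} = F_{0i}'' - (m-1) F_{0i}' - F_{0i}.
\]
We have $\Delta h = h'' - (m-1)h' + \sum_i J_i^2 h$, where $J_i$ is the
infinitesimal rotation of the plane spanned by $e_0$ and $e_i$. A direct
calculation gives
\[
\sum_i |J_i h|^2 - 2 \big( |h|^2 - (\Tr h)^2 \big) =
2m \sum_i h_{0i}^2 + 2(m-1) h_{00}^2 + 2 \Big( \sum_i h_{ii} \Big)^2 \ge 0.
\]
Thus $|h|$, $|P|$ and $|F|$ are subsolutions of
$\partial_\tau w = w'' - (m-1)w'$. The function
$\exp(\frac\sigma2 - \frac{2m-3}{4} \tau)$ is a solution. Comparison from
initial times tending to $-\infty$ gives $u = 0$.
\end{proof}

\subsection{Collars}

Fix a basis $\{\gamma_{j,a}\}$ of $\pi_j$, and define the {\em depth} on $Y$ by
\[
\sigma_j = -\tfrac12 \log \sum_a d_{\gamma_{j,a}}^2.
\]
It is $\overline\Lambda_j$-invariant, and $|\partial_\tau \sigma_j|$ is bounded
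in terms of $K$. The corresponding function $\sigma_j^X$ on the model is
smoothly asymptotic, in the $j$-th cusp, to $\sqrt\kappa$ times a Busemann
function. Fix $S_1$ so large that the two are very close where
$\sigma_j^X \ge S_1 - 1$, and that these regions give disjoint cusp
neighborhoods in $N$. Fix $R_1$ so that the translates of $B(o,R_1)$ under
$\pi \times \R^k$ cover all points of $X$ of depth at most $S_1 + 1$.

The {\em core} of $Y$ is the union over $\tau$ of the balls $B(x(\tau),R_1)$.
We set $\sigma = S_1$ on it. For small $\epsilon$, the charts along the track
single out a connected component of
\[
\{ S_1 \le \sigma_j \le S \} \subset Y \times (-\infty,0].
\]
We call it the $j$-th {\em collar of depth $S$}, and set $\sigma = \sigma_j$
on it.

\begin{definition}
A point $(y,\tau)$ of the $j$-th collar is an {\em $\eta$-cusp point} if there
is an $\eta$-chart centered at a point $p \in X$ of the same depth, with
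$\psi(p) = y$, such that on $B(p,1)$ the algebra $\psi^* \z$ is $\eta$-close to
the translations and $\psi^* \sigma_j$ is $\eta$-close to $\sigma_j^X$ in
$C^2$. An $\epsilon$-limit is {\em $(\eta,S)$-good} if $\epsilon \le \eta$ and
its collars of depth $S$ consist of $\eta$-cusp points.
\end{definition}

In the model, a collar is compact modulo $\pi_j \times \R^k$. Hence, given
$\eta$ and $S$, every $\epsilon$-limit with sufficiently small $\epsilon$ is
$(\eta,S)$-good. On a good collar $|\nabla \sigma|$ is close to $\sqrt\kappa$.
A path in spacetime can leave the collar only through the levels
$\sigma = S_1$ and $\sigma = S$.

\begin{lemma} \label{deep}
Let $(y_i,\tau_i)$ be collar points of $(\eta_i,S_i)$-good flows. Suppose that
$\eta_i \to 0$, $\sigma(y_i,\tau_i) \to \infty$ and
$S_i - \sigma(y_i,\tau_i) \to \infty$. Then the flows based at these points
converge to the model flow. The functions $\sigma - \sigma(y_i,\tau_i)$
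converge to $\sqrt\kappa$ times a Busemann function that does not depend on
$\tau$. The limit of $\overline\Lambda_j$ contains the translations of its
horospheres.
\end{lemma}
\begin{proof}
Any fixed backward parabolic neighborhood eventually lies in the collar. So the
limit is the model flow, and at each time the limit of the depth is
$\sqrt\kappa$ times a Busemann function. By Lemma \ref{rank}.2, the limit of
$\overline\Lambda_j$ contains a freely acting $\R^{n-1}$. This group preserves
the depth, so it consists of the translations of the horospheres and of $\R^k$.
By (F3) the limiting depth is $-\frac12 \log \sum_a |\xi_a|^2$, for fields
$\xi_a$ in its Lie algebra. Since the depth is linear in the Busemann function,
the $\xi_a$ are tangent to $H^m$. Their normalized lengths then do not depend
on $\tau$.
\end{proof}

\begin{lemma} \label{decay}
If $\eta$ is small, then every $(\eta,S)$-good flow satisfies
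$|u| \le e^{(\sigma - S)/2}$ on its core and on its collars of depth $S$.
\end{lemma}
\begin{proof}
Otherwise there are $(\eta_i,S_i)$-good flows with $\eta_i \to 0$, for which
the supremum $\nu_i$ of $|u| e^{(S_i - \sigma)/2}$ over the core and collars
exceeds $1$. This supremum is finite. Choose $(y_i,\tau_i)$ at which at least
half of it is attained. Since $u \to 0$ uniformly, we have
$S_i - \sigma(y_i,\tau_i) \to \infty$. Shift $\tau_i$ to $0$ and divide $u$ by
$|u(y_i,0)|$. The resulting tensors are bounded by
$2 e^{(\sigma - \sigma(y_i,0))/2}$. By the derivative estimates above, they
converge to a nonzero solution of \eqref{linear} for $\tau \le 0$.

If $\sigma(y_i,0) \to \infty$, then Lemma \ref{deep} puts us in case 2 of Lemma
\ref{linearliouville}. Otherwise we can move $y_i$, by an element of
$\overline\Gamma$, to within a bounded distance of the track. The limit is then
invariant under $\pi \times \R^k$, so it is defined on $N$. At a fixed time,
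choose the basis of $\z$ so that $G(y_i) = I$. The $\Gamma$-invariant functions
$(G - I)/|u(y_i,0)|$ converge to a primitive of the limit of $P$. So we are in
case 1. Both cases give a contradiction.
\end{proof}

\begin{lemma} \label{extend}
For each small $\eta$ there is an $S_0$ such that an $(\eta,S)$-good flow with
$S \ge S_0$ is $(\eta,S+1)$-good.
\end{lemma}
\begin{proof}
It suffices to show that if $S$ is large, then all points within distance
$2/\sqrt\kappa$ of the level $\sigma = S$ of a collar are $\eta$-cusp points.
The gradient flow of $\sigma$ then extends the collar. So take points
$(y_i,\tau_i)$ on the level $S_i$ of $(\eta,S_i)$-good collars, with
$S_i \to \infty$. Shift $\tau_i$ to $0$ and pass to the limit.

The group $\Lambda_j$ has infinite index in $\Gamma$, so it does not act
cocompactly on an admissible flow. By Lemma \ref{rank}.2, the limit is an
invariant flow on $t \in (0,1]$. The algebra $\z$ converges to a
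$k$-dimensional subspace of $\R^{n-1}$. By (F3), $\sigma - S_i$ converges to
$\sigma_\infty = -\frac12 \log \sum_a |\xi_a|^2$ with $\xi_a \in \R^{n-1}$. The
level $\sigma = S_i$ moves with bounded speed. Hence the collars converge to a
continuous family of half-lines $I_\tau$, on which $\sigma_\infty$ increases
from $-\infty$ to $0$. By Lemma \ref{decay}, $|u| \le e^{\sigma_\infty/2}$ on
$I_\tau$.

We verify \eqref{cusphyp}. The orbits are level sets of $\sigma_\infty$, so $A$
is close to $-\sqrt\kappa \, \Pi$ on $I_\tau$. Let $\overline A$ be the shape
operator of the orbits in the base, and let $\overline H$ be its trace. The
definition of $h$ and the Gauss equation give
\[
\overline A_s + \overline H \, \overline A = \tfrac12 I + O(|h|), \qquad
\overline H^2 - \Tr \overline A^2 = (m-1)(m-2)\kappa + O(|h|).
\]
Here $-\overline H$ is close to $(m-1)\sqrt\kappa$, while
$\partial_s \sigma_\infty$ is close to $\sqrt\kappa$. Integrating the
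trace-free part of the first equation to the left from the endpoint of
$I_\tau$, we find that the trace-free part of $\overline A$ is
$O(e^{\sigma_\infty/2})$. As $m \ge 3$, the second equation then gives
$\overline A = -\sqrt\kappa \, I + O(e^{\sigma_\infty/2})$. The remaining
blocks of $A$ are components of $P$ and $F$. Thus
\[
A + \sqrt\kappa \, \Pi = O(e^{\sigma_\infty/2}).
\]
The higher derivatives of this tensor are bounded, and
$\nabla_s \Pi = O(|F|)$. By interpolation, $|V| = O(e^{\sigma_\infty/4})$.
Finally,
\[
\partial_s \sigma_\infty =
- \frac{\sum_a \langle A\xi_a, \xi_a \rangle}{\sum_a |\xi_a|^2}
\]
is close to $\sqrt\kappa$. So $\sum_a |\Pi\xi_a|^2$ is comparable to
$\sum_a |\xi_a|^2$ on $I_\tau$. After slightly shortening the half-lines, we
can therefore apply Proposition \ref{cusprigidity}.

It shows that the limit is the model flow. The components of the $\xi_a$ along
$\R^k$ have constant unnormalized length. At the endpoint of $I_\tau$ this
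length is at most $\sqrt t$, so it is zero. Hence $\sigma_\infty$ is
$\sqrt\kappa$ times a Busemann function on the whole limit. For large $i$, all
points within distance $2/\sqrt\kappa$ of $y_i$ are then $\eta$-cusp points.
\end{proof}

A flow that is $(\eta,S)$-good for all $S$ has $u = 0$ on its core and collars,
by Lemma \ref{decay}. Its local base is then Einstein. Let $W$ be the Weyl
tensor of the base.

\begin{lemma} \label{weyl}
There is an $L > S_1$ such that, if $\eta$ is small and the flow is
$(\eta,S)$-good for all $S$, then on each collar
$|W| \le 2 e^{L - \sigma} \sup_{\sigma \le L} |W|$.
\end{lemma}
\begin{proof}
Work at a fixed time and assume that $W \ne 0$. For $\lambda > 0$, consider the
bounded function $|W|/(e^{-\sigma} + \lambda)$ on the collar. We claim that, for
a suitable $L$, it attains half of its supremum only where $\sigma \le L$. The
lemma follows by letting $\lambda \to 0$.

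If the claim fails, there are such points $y_i$ with $\eta_i \to 0$ and
$\sigma(y_i) \to \infty$. On an Einstein manifold $\Delta W = \Riem * W$. So by
Lemma \ref{deep}, $W/|W(y_i)|$ converges to a nonzero trace-free curvature
tensor on $H^m$, which we again call $W$. It satisfies the second Bianchi
identity, is invariant under horospherical translations, and is bounded as
$\sigma \to \infty$. In the frame of Lemma \ref{linearliouville}, put
$E_{jl} = W_{0j0l} = -\sum_i W_{ijil}$. The Bianchi identities give
\[
W_{ij0l}' = 3 W_{ij0l}, \qquad
W_{ijpl}' = 2 W_{ijpl} - (\delta_{ip} E_{jl} + \delta_{jl} E_{ip}
- \delta_{il} E_{jp} - \delta_{jp} E_{il}).
\]
Hence $(\sum W_{ijpl}^2)' = 4 \sum W_{ijpl}^2 + 8|E|^2$. So a solution that is
bounded as $\sigma \to \infty$ vanishes, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{liouville}}

Fix $\eta$ so that Lemmas \ref{decay}--\ref{weyl} hold. If $\epsilon$ is small,
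then an $\epsilon$-limit $Y$ is $(\eta,S_0)$-good. It is therefore
$(\eta,S)$-good for all $S$, and $u = 0$ on its core and collars. The
$\overline\Gamma$-translates of these form an open and closed set, so they
cover $Y$. Thus the universal cover of $Y$ is a product $B \times \R^k$, with
$g(t) = t g_B + g_{\R^k}$. Here $B$ is a simply connected Einstein manifold
whose sectional curvatures are close to $-\kappa$.

The relations of a finite presentation of $\pi$ can be checked in a chart on
the track. So the action of $\pi$ lifts to $B \times \R^k$. It commutes with
the translations of $\R^k$, so each generator acts on $\R^k$ by a translation.
Along the track, its unnormalized displacement is at most $C\sqrt t$ for all
$t \in (0,1]$. Hence $\pi$ acts trivially on $\R^k$.

{\em The base is hyperbolic.} Let $o(1)$ denote quantities that tend to zero
with $\epsilon$. The action of $\pi$ on $B$ converges, as $\epsilon \to 0$, to
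its action on $H^m$. By Lemma \ref{weyl}, $|W| \le o(1) e^{-\sigma}$ on the
collars.

The function $\sum_a d_{\gamma_{j,a}}^2$ is convex on $B$. Its sublevel sets
are connected, so one of them is the lifted collar, and its infimum is not
attained. Hence $\pi_j$ is parabolic. It fixes a point at infinity and
preserves the horospheres centered there. Along a ray to this point the
displacements decay exponentially, so $\sigma$ grows at least linearly. By the
Riccati equation, the shape operators of the horospheres differ from
$-\sqrt\kappa \, I$ by $o(1) e^{-c's}$. Here $c' > 0$ is a constant and $s$ is
the distance from a fixed horosphere $\Sigma$ in the collar. The Busemann
function is $C^2$ \cite{HI1977}. So the rays identify the horoball with
$\Sigma \times [0,\infty)$, by a $C^1$-diffeomorphism that is
$(1+o(1))$-bi-Lipschitz for the metric
$ds^2 + e^{-2\sqrt\kappa s} g_\Sigma$.

Over a fixed compact part of $N$, we can make a chart on the track exactly
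equivariant by taking centers of mass. Near $\Sigma$ it is $C^1$-close to the
parametrization by rays. After interpolating and smoothing, we obtain a
$\pi$-equivariant local diffeomorphism $H^m \to B$. It pulls $g_B$ back to an
Einstein metric $g'$ on $N$ with $(1-o(1)) g_N \le g' \le (1+o(1)) g_N$. As
$g'$ is complete, the map is a diffeomorphism.

We now use Bamler's theorem \cite[Theorem 1.1]{Bamler2014}. It states that if a
smooth metric on a finite-volume hyperbolic manifold of dimension at least
three is sufficiently $C^0$-close to the hyperbolic metric, then a normalized
Ricci flow starting from it exists for all time and converges to the hyperbolic
metric in the pointed smooth sense. This flow is obtained from the
Ricci--DeTurck flow, so its curvature is $O(t^{-1})$ as $t \to 0$. Since $g'$
has bounded curvature, the flow has bounded curvature up to $t=0$
\cite[Theorem 3.1]{Chen2009}. By \cite{CZ2006} it is the constant flow. So
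$g'$ is hyperbolic if $\epsilon$ is small. By Mostow--Prasad rigidity, $B$ is
equivariantly isometric to $H^m$.

{\em The limit is simply connected.} The lifts to $X$ of the elements of
$\overline\Gamma$ form a group to which Lemma \ref{cusps}.1 applies. Let $\phi$
be a deck transformation of $X \to Y$, and let $\zeta$ be a parabolic fixed
point. Take $p \in X$ deep in a horoball at $\zeta$. Both $\pi_\zeta$ and
$\pi_{\phi\zeta}$ have bases with small displacement at the image of $p$ in
$Y$. The same holds in the approximating admissible flows, so the Margulis
lemma gives $\phi\zeta = \zeta$. Hence $\phi$ acts trivially on $H^m$. Since it
preserves the fields in $\z$, it is a translation of $\R^k$.

Thus $Y = H^m \times (\R^k/\Delta)$ for a discrete group $\Delta$. The group
$Z$ commutes with $\pi$ and with $\z$, so it consists of translations of
$\R^k/\Delta$. The chain in Lemma \ref{rank}.1 now forces $\Delta = 0$. This
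proves Theorem \ref{liouville}. \qed

\subsection{Tracks}

\begin{proposition} \label{tracks}
Given $\epsilon > 0$, there is a $\delta > 0$ such that in an admissible flow,
each $\delta$-standard point is the start of an $\epsilon$-track that is
defined for as long as the flow. If the flow exists for all large $t$, then the
track can be chosen so that $x(\tau)$ is $\epsilon(\tau)$-standard, with
$\epsilon(\tau) \to 0$. The rescaled flows, based on the track, then converge
equivariantly to the model flow.
\end{proposition}
\begin{proof}
We may assume that $\epsilon \le \epsilon_0$, and that each
$2\epsilon$-standard point of $X$ is within distance $\frac12$ of
$\{o\} \times \R^k$. Theorem \ref{liouville} and compactness give the following
statement. For each $\delta'$ there is an $L(\delta')$ such that, if an
$\epsilon$-track is defined on $[\tau - L(\delta'), \tau]$, then there is a
$\delta'$-standard point within distance $1$ of $x(\tau)$ at time $\tau$.

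By Lemma \ref{basic}.1, choose $\delta'$ so that a $\delta'$-standard point
remains $\epsilon$-standard for one unit of time. Then choose $\delta$ so that
a $\delta$-standard point remains $\epsilon$-standard for time $L(\delta')$.
After this initial period, we extend the track one unit of time after another,
each time jumping to a $\delta'$-standard point. As the track gets longer, we
can let $\delta'$ tend to zero. The last statement follows from Theorem
\ref{liouville} for $t \le 1$, and from Lemma \ref{basic}.1 for $t \ge 1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{persist}]
Identify $\pi_1(T^k)$ with $\Z^k$ using a basis of length $O(\delta)$. The
universal cover of $M$ is an admissible flow. At time $t_0$ it has a point that
is as standard as we wish, provided that $\delta$ is small. Apply Proposition
\ref{tracks}. By Lemma \ref{cusps}.3, the limit group of $\Gamma$ along the
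track is $\pi \times \R^k$. So the limit groupoid of $\widehat M$ is
$(N \times \R^k) \rtimes \R^k$, with the flow \eqref{soliton}.
\end{proof}

\section{Graph Manifolds} \label{graph}

In this section we prove Theorem \ref{main}. The proof is a continuity argument
for the type-III bound. As long as the bound holds, the pieces persist by
Proposition \ref{tracks}. The maximum principle then shows that the rest of the
manifold stays collapsed along tori, and Corollary \ref{neckbound} improves the
bound there.

\subsection{Walls}

The manifold $M$ is aspherical and its pieces are $\pi_1$-injective
\cite{FLS2015}. The universal cover $\widetilde M$ is a tree of lifts of
pieces. For each $v$, fix a lift of the $v$-th piece, with stabilizer
$\Gamma_v = \pi_1(N_v) \times \Z^{k_v}$. The edges of the tree are the
{\em walls}, which are the lifts of the gluing tori. Let
$\Lambda_w \cong \Z^{n-1}$ be the stabilizer of a wall $w$. The walls adjacent
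to a lifted piece correspond to its parabolic fixed points.

\begin{lemma} \label{walls}
If $\Lambda_w$ and $\Lambda_{w'}$ generate a virtually nilpotent group, then
$w = w'$.
\end{lemma}
\begin{proof}
The group has infinite index in $\pi_1(M)$. It is the fundamental group of a
noncompact aspherical $n$-manifold, so its Hirsch length is at most $n-1$.
Hence $\Lambda_w \cap \Lambda_{w'}$ has rank $n-1$. This intersection fixes the
path from $w$ to $w'$ in the tree. But the stabilizers of two distinct walls of
the same lifted piece meet in $\Z^{k_v}$, whose rank is at most $n-3$.
\end{proof}

Choose bases $\{\gamma_{w,a}\}$ of the groups $\Lambda_w$, equivariantly under
$\pi_1(M)$. Put
\[
f_w = \sum_a d_{\gamma_{w,a}}^2, \qquad \Phi = \inf_w f_w.
\]
The function $\Phi$ is continuous and descends to $M$. Suppose that
$|\Riem| \le K$. By (F2) and Lemma \ref{walls}, at a point where
$\Phi < \mu^2$ there is exactly one wall with $f_w < \mu^2$, and this wall is
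locally constant.

Given points $x_v \in \widetilde M$, let $\varrho$ denote the distance to the
union of their $\pi_1(M)$-orbits.

\begin{lemma} \label{annulus}
Given $K$ and $\epsilon$, there are $R$ and $\epsilon_1$ such that if
$|\Riem| \le K$ and each $x_v$ is $\epsilon_1$-standard for $\Gamma_v$, then
$\Phi < \epsilon^2/2$ wherever $R \le \varrho \le R+10$.
\end{lemma}
\begin{proof}
Choose $R$ so that in each model, every point at distance at least $R-1$ from
the orbit $(\pi \times \R^k) o$ has $f_w < \epsilon^2/4$ for some cusp. Now let
$\epsilon_1 \to 0$ and use Lemma \ref{basic}.2.
\end{proof}

\subsection{Long-time existence}

\begin{proposition} \label{existence}
Given $M$ and $K_1$, there are $K$, $\epsilon$, $R$ and $\delta$ with the
following property. Suppose that a metric $g(1)$ on $M$, lifted to
$\widetilde M$, satisfies the following conditions.\\
1. $|\Riem| < K_1$ and $\inj > K_1^{-1/2}$.\\
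2. For each $v$ there is a point $x_v$ that is $\delta$-standard for
$\Gamma_v$.\\
3. $\Phi < \epsilon^2/2$ wherever $\varrho \ge R$.\\
Then the Ricci flow exists for all $t \ge 1$, and the normalized metrics
satisfy
\begin{equation} \label{boot}
|\Riem| \le K, \qquad \inj(\widetilde M) \ge K^{-1/2}.
\end{equation}
\end{proposition}
\begin{proof}
By short-time estimates and \cite{CGT1982}, there are $\theta > 0$ and $K_2$,
depending only on $n$ and $K_1$, with the following properties. For
$t \in [1,1+\theta]$, the bounds \eqref{boot} hold with $K_2$ in place of $K$,
and lengths change by a factor of at most $1.1$. Take $K_0$ from Corollary
\ref{neckbound}. Choose $K$ larger than $K_0 + 2$, larger than $K_2$, and
larger than twice the curvature of each model.

We claim that if $\epsilon$ is small and \eqref{boot} holds on $[1,T]$, with
$T \ge 1+\theta$, then at time $T$ we have
\begin{equation} \label{improved}
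|\Riem| \le K_0 + 1 \quad \text{and} \quad \inj \ge (K_0+1)^{-1/2}
\quad \text{wherever } \Phi \le \epsilon^2.
\end{equation}
Otherwise, let $\epsilon \to 0$, rescale the flows by $T^{-1}$, and take a
limit at the offending points. It is defined on an interval $(t_0,1]$ with
$0 \le t_0 < 1$. By Lemma \ref{rank}.2, applied to $\Lambda_w$, it is an
invariant flow. If $t_0 > 0$, then it satisfies the bound $K_2$ just after
$t_0$. So Corollary \ref{neckbound} gives a contradiction.

Fix such an $\epsilon < \mu$, small enough for Lemma \ref{subsolution} to apply
for $t \ge 1+\theta$. The derivative bounds needed there come from Shi's
estimates. Take $R$ and $\epsilon_1$ from Lemma \ref{annulus}. Decrease
$\epsilon_1$ so that \eqref{boot} holds strictly on the $R$-ball around any
$\epsilon_1$-standard point. Finally, take $\delta$ from Proposition
\ref{tracks}, for tracks of accuracy $\epsilon_1$.

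Suppose that $[1,T]$ is the maximal interval on which \eqref{boot} holds, and
that $T < \infty$. Then $T > 1+\theta$. Each $x_v$ is the start of an
$\epsilon_1$-track on this interval. Define $\varrho$ using these tracks, and
put
\[
\varphi(\tau) = \max \Big( \epsilon^2/2, \ \sup_{\varrho \ge R} \Phi \Big).
\]
By Lemma \ref{annulus}, if $\varphi > \epsilon^2/2$, then the supremum is
attained where $\varrho > R+10$. In particular, $\varphi$ is continuous in
spite of the jumps of the tracks. For $t \le 1+\theta$ we have
$\varphi < \epsilon^2$.

Suppose that at a later time $\epsilon^2/2 < \varphi \le \epsilon^2$, and let
$y$ be a point at which the supremum is attained. Then $\Phi \le \Phi(y)$ on
$B(y,1)$, and $\Phi = f_w$ on this ball for a single wall $w$. By Lemma
\ref{subsolution}, in the sense of forward difference quotients,
\begin{equation} \label{phidecay}
\frac{d\varphi}{d\tau} \le -\frac12 \varphi.
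\end{equation}
Hence $\varphi < \epsilon^2$ up to time $T$.

At time $T$, every point therefore has $\varrho \le R$ or
$\Phi < \epsilon^2$. In both cases \eqref{boot} holds strictly, in the second
case by \eqref{improved}. Since $M$ is compact, the flow continues past $T$
with the same bounds. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The three conditions of Proposition \ref{existence} are open. We show that they
can be satisfied, for a $K_1$ that does not depend on $\epsilon$, $R$ or
$\delta$.

Truncate each $N_v$ at a large depth $D$, and take its product with a flat
torus of diameter $1/D$. Near a boundary torus the metric has the form
$ds^2 + G(s)$, where $G$ is a geodesic in ${\mathcal P}$ of speed $1/\sqrt2$.
Reparametrize this geodesic so that it comes to rest after one more unit of
$s$. The gluing maps are affine, so two boundary tori that are to be glued give
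two points of the same space ${\mathcal P}$. Join them by a geodesic segment,
parametrized with bounded speed and acceleration and at rest near its ends.
This defines a metric on $M$.

As in Subsection \ref{speedsection} and Corollary \ref{neckbound}, its
curvature and the injectivity radius of $\widetilde M$ are bounded
independently of $D$. This gives condition 1. The length of a fixed vector is a
convex function along geodesics in ${\mathcal P}$. So $f_w$ tends to zero
uniformly on the inserted neck as $D \to \infty$. Conditions 2 and 3 then hold
for large $D$, by the choice of $R$. This proves part 1 of the theorem.

For part 2, choose tracks $x_v(\tau)$ whose accuracy tends to zero, as in
Proposition \ref{tracks}, and let $p_v(s)$ be the image of $x_v(\log s)$ in
$M$. The lifted flows converge to the model. It remains to show that the limit
group of $\pi_1(M)$ is the same as that of $\Gamma_v$. Suppose that
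$\phi_i \in \pi_1(M)$ converges to $\phi$. By Lemmas \ref{cusps}.2 and
\ref{walls}, for large $i$ the element $\phi_i$ takes the wall corresponding to
a parabolic fixed point $\zeta$ to the wall corresponding to $\phi\zeta$. Apply
this to two such points. Two walls of a lifted piece determine that piece, so
$\phi_i \in \Gamma_v$. Part 2 now follows from Lemma \ref{cusps}.3.

For part 3, let $\epsilon' < \epsilon$ be arbitrary, and take $R' \ge R$ from
Lemma \ref{annulus} for $\epsilon'$. For large $\tau$ the tracks are accurate
enough for that lemma to apply. Define $\varphi$ using $\epsilon'$ and $R'$.
Inequality \eqref{phidecay} holds whenever $\varphi > (\epsilon')^2/2$. So
eventually $\Phi \le (\epsilon')^2$ wherever $\varrho \ge R'$. Hence
$\Phi(q_i) \to 0$. By \eqref{boot} and Lemma \ref{rank}.2, the lifted flows
subconverge to an invariant flow. The limit of $(M, q_i, g_{s_i}(1))$ is a
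quotient of its orbit space $\R$. It is noncompact, because the diameter of
$(M, g_{s_i}(1))$ tends to infinity. So it is one-dimensional. \qed

\end{document}
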